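\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\ff}{\mathbb F}
\newcommand{\Map}{\mathsf{Map}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\step}[1]{\medskip\noindent{\sl #1}}

\begin{document}

\title[Unsolvability for simply connected symplectic $4$-manifolds]
{Complements of pseudoholomorphic tori\\
and unsolvability of the classification\\
of simply connected symplectic $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

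\begin{abstract}
We show that no algorithm decides whether two closed simply connected
symplectic $4$-manifolds are symplectomorphic, or whether they are deformation
equivalent, even within one homeomorphism type. The word problem enters through
the fundamental group of the complement of a pseudoholomorphic torus which
survives every deformation.

The construction also shows that Hurwitz equivalence of positive Dehn twist
factorisations is undecidable, answering a question of Auroux.
\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Donaldson's theory of Lefschetz pencils \cite{Do} describes closed symplectic
$4$-manifolds by finite combinatorial data, and so it makes sense to ask whether
they can be classified effectively. The usual obstacle to such a classification,
found by Markov \cite{Ma}, is the fundamental group. Without it the topological
problem is solvable: by Freedman's theorem \cite{Fr} the intersection form of a
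closed simply connected smooth $4$-manifold determines its homeomorphism type.
In dimensions $\geq5$ even the diffeomorphism problem for simply connected
manifolds is solvable \cite{Na-We}. In this paper we prove that the symplectic
problem in dimension $4$ is not.

Two symplectic manifolds are \emph{deformation equivalent} if, after an
identification by some diffeomorphism, their forms are joined by a path of
symplectic forms. We write $Z'\#_\varphi Z$ for the symplectic sum along a
surface $\Sigma$ of square zero with gluing map $\varphi:\Sigma\to\Sigma$, see
\S\ref{sums}, and $\ff_n$ for the free group of rank $n$.

\begin{mainthm}\label{main}
There exist closed symplectic $4$-manifolds $Z',Z$, a symplectic surface
$\Sigma$ of square zero embedded in both, and a homomorphism
$w\mapsto\varphi_w$ from some $\ff_n$ to the symplectomorphism group of
$\Sigma$, such that the sums $X_w:=Z'\#_{\varphi_w}Z$ have the following
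properties.
\begin{itemize}
\item[\sl i)] All $X_w$ are simply connected and mutually homeomorphic.
\item[\sl ii)] They fall into infinitely many deformation classes.
\item[\sl iii)] Every computable function $f:\ff_n\to\zz$ such that $f(w)$
depends only on the symplectomorphism type of $X_w$ is constant.
\end{itemize}
In particular, for no $w_0$ is there an algorithm which decides, given $w$,
whether $X_w$ is symplectomorphic to $X_{w_0}$. The same holds for deformation
equivalence.
\end{mainthm}

The manifold $X_w$ is assembled from two fixed pieces by a word in $n$ fixed
maps. Hence the conclusion applies to any finite description of symplectic
manifolds in which such a gluing can be carried out. We do not know whether the
$X_w$ are diffeomorphic, but either answer has a strong consequence.

\begin{maincor}\label{dicho}
At least one of the following holds.
\begin{itemize}
\item[\sl i)] Some closed simply connected $4$-manifold carries infinitely many
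symplectic forms no two of which are deformation equivalent.
\item[\sl ii)] The diffeomorphism problem for closed simply connected
$4$-manifolds is unsolvable.
\end{itemize}
\end{maincor}

A Lefschetz fibration over $S^2$ is encoded by a \emph{positive relator}, that
is, a factorisation of the identity into right-handed Dehn twists, up to Hurwitz
moves and global conjugation. Auroux \cite{Au-2} asked whether this equivalence
is decidable. The first half of our construction gives the answer.

\begin{mainthm}\label{hurwitz}
On every closed oriented surface of sufficiently large genus there is a positive
relator $W_0$ such that no algorithm decides whether a given positive relator is
Hurwitz equivalent to $W_0$. This is so whether or not global conjugation is
allowed.
\end{mainthm}

The closest earlier results known to us are the following. Gompf \cite{Go}
realised all finitely presented groups by closed symplectic $4$-manifolds, and
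\cite{ABKP,Ko} did so by Lefschetz fibrations. These theorems do not produce
the equivalences which an unsolvability proof requires. Seidel \cite{Sei-2} and
McLean \cite{McL} obtained unsolvability results for \emph{open} symplectic
manifolds of higher dimension, using symplectic homology. Liberman and Teicher
\cite{Li-Te} proved that Hurwitz equivalence is undecidable for tuples of
\emph{arbitrary} braids. Fintushel and Stern \cite{Fi-St} distinguished
homeomorphic symplectic $4$-manifolds with equal Seiberg--Witten invariants by
passing to covering spaces, which are not available here.

\subsection{Torus groups.}
The idea which lets us dispense with the fundamental group resembles an argument of
Shevchishin \cite[proof of Theorem 1, Step 1]{Sh}. He joins two tame almost
complex structures by a generic path, observes that a one-dimensional moduli
space of embedded curves over this path is compact, and reads off a smooth
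isotopy from an arc in it. There the argument serves to construct isotopies of
ruled surfaces. We use a similar one as an obstruction: the fundamental group of the
\emph{complement} of the curve is the same at both ends of the arc.

\begin{defi}\label{def-groups}
Let $X$ be a closed simply connected symplectic $4$-manifold with $b^+>1$. A
\emph{torus class} is a primitive class $A\in H_2(X,\zz)$ with
$A^2=c_1\cdot A=0$. For a group $\Gamma$, let $\nu(A,\Gamma)\in\zz_2$ be the
number of $J$-holomorphic tori $C$ in the class $A$ with
$\pi_1(X\setminus C)\cong\Gamma$, for a generic tame $J$. We call $\Gamma$ a
\emph{torus group} of $X$ if $\nu(A,\Gamma)\neq0$ for some torus class $A$ whose
Gromov--Taubes invariant $\Gr(A)$ is non-zero.
\end{defi}

Up to isomorphism the torus groups form a finite set which depends only on the
deformation class (Proposition \ref{invariance}). Theorem \ref{main} is deduced
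from the next result.

\begin{mainthm}\label{realise}
Let $G$ be a finitely presented perfect group which is the normal closure of one
element. Then there exist an epimorphism $\ff_n\to G$, closed symplectic
$4$-manifolds $Z',Z$ containing a symplectic surface $\Sigma$ of square zero,
and a homomorphism $w\mapsto\varphi_w$ from $\ff_n$ to the symplectomorphism
group of $\Sigma$, such that the sums $X_w=Z'\#_{\varphi_w}Z$ satisfy:
\begin{itemize}
\item[\sl i)] all $X_w$ are simply connected, mutually homeomorphic, and have
$b^+>1$;
\item[\sl ii)] if $w=w'$ in $G$, then $X_w$ and $X_{w'}$ are symplectomorphic;
\item[\sl iii)] $G/\ncl w$ is a torus group of $X_w$.
\end{itemize}
\end{mainthm}

\begin{rem}
Fundamental groups of complements have been used to distinguish symplectic
surfaces inside a given manifold, see for example \cite{PPV}. Smooth isotopy
classes of surfaces are used in \cite{LWXZ} to show that certain diffeomorphic
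symplectic forms are not isotopic.
\end{rem}

\section{Definitions and auxiliary results.}

\subsection{Pseudoholomorphic tori and their complements.}
We use transversality for simple curves, the adjunction formula and Gromov
compactness as in \cite{We}. The invariant $\Gr(A)$ is a weighted count, for
generic tame $J$, of unions of disjoint embedded $J$-holomorphic curves with
multiplicities and with total class $A$. A single regular torus of multiplicity
one has weight $\pm1$, see \cite{Ta-1,McD}. For $b^+>1$ Taubes \cite{Ta-2}
identified $\Gr$ with the Seiberg--Witten invariant. In particular $\Gr$ is a
deformation invariant and vanishes on all but finitely many classes.

\begin{prop}\label{invariance}
Let $X$ be as in Definition \ref{def-groups}.

{\sl i)} The numbers $\nu(A,\Gamma)$ are well defined and invariant under
deformations of the symplectic form. Up to isomorphism $X$ has finitely many
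torus groups.

{\sl ii)} Let $J$ be tame and let $F$ be an embedded $J$-holomorphic torus in a
torus class, with invertible normal Cauchy--Riemann operator. Assume that $F$ is
the only positive integral combination of $J$-holomorphic curves in the class
$[F]$. Then $\pi_1(X\setminus F)$ is a torus group of $X$.
\end{prop}

\begin{proof}
{\sl i)} Let $\omega_t$, $t\in[0,1]$, be a path of symplectic forms and $J_t$ a
generic path of $\omega_t$-tame structures with given generic ends. Let
$\mathcal M$ be the space of pairs $(t,C)$, where $C$ is a $J_t$-holomorphic
curve with smooth domain of genus one in the class $A$. Such a curve is simple
because $A$ is primitive, and embedded by the adjunction formula. So
$\mathcal M$ is a $1$-manifold whose boundary lies over $t=0,1$.

We claim that $\mathcal M$ is compact. A simple curve of genus $k$ has index
$2(c_1+k-1)$, and along a generic path the index is at least $-1$. Hence simple
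spheres have $c_1\geq1$ and simple tori have $c_1\geq0$. In a stable limit of
curves from $\mathcal M$ each non-constant component covers a simple sphere or a
simple torus. Since $c_1\cdot A=0$, spheres do not occur. Thus exactly one
component is non-constant, it has genus one, and by stability there are no other
components. This proves the claim.

Along a component of $\mathcal M$ the embedded tori vary by an ambient isotopy,
so $\pi_1(X\setminus C)$ is constant. The components on which this group is
$\Gamma$ have an even number of boundary points, which gives the invariance.
Finally, only finitely many classes have $\Gr(A)\neq0$, and each torus class
contains finitely many tori for generic $J$.

{\sl ii)} Take generic structures $J_k\to J$ and $J_k$-holomorphic cycles in the
class $[F]$ with embedded components. The components have bounded area, hence
lie in finitely many classes, hence have bounded genus. By Gromov compactness
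and the assumption, the cycles converge to $F$ with multiplicity one. Every
component has a non-constant limit. So for large $k$ the cycle is a single curve
in the class $[F]$, a torus by adjunction, and it is close to $F$. By the
implicit function theorem there is exactly one such torus, and it is isotopic to
$F$. Therefore $\Gr([F])=\pm1$ and $\nu([F],\pi_1(X\setminus F))=1$.
\end{proof}

\subsection{Lefschetz fibrations and symplectic sums.}\label{sums}
For Lefschetz fibrations we refer to \cite{Go-St}, and for the mapping class
group $\Map(\Sigma)$ and Dehn twists $\tau_\gamma$ to \cite{F-M}. Let $Z\to S^2$
be a Lefschetz fibration with regular fibre $\Sigma$. Its \emph{monodromy group}
is generated by the twists along the vanishing cycles. The group
$\pi_1(Z\setminus\Sigma)$ is the quotient of $\pi_1(\Sigma)$ by the normal
closure of these cycles. If there is a section, the meridian of $\Sigma$ is
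trivial in this group, so that it equals $\pi_1(Z)$.

Let $(\Sigma,\sigma)$ be a symplectic surface in a symplectic $4$-manifold $Z$,
with a framing of the normal bundle. Fibres will always carry the framing
induced by the fibration. Choose a product neighbourhood in this framing. Then
the end of $Z\setminus\Sigma$ is $\Sigma\times S^1\times(0,\delta)$ with the
form $\sigma+dr\wedge d\theta$, and we attach to it the boundary $\{r=0\}$.
Given a second such manifold $Z'$ and a symplectomorphism $\varphi$ of $\Sigma$,
glue the boundary on the side of $Z'$ to that on the side of $Z$ by
$(x,\theta)\mapsto(\varphi(x),-\theta)$. The result is the \emph{symplectic sum}
$Z'\#_\varphi Z$ of \cite{Go}. It contains a \emph{neck}
$\Sigma\times S^1\times(-\delta,\delta)$ with the product form. A sum of two
Lefschetz fibrations with sections is smoothly again a Lefschetz fibration with
a section, and the squares of the sections add.

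To control the symplectic form exactly, and not only up to deformation, we need
a normalisation of $\varphi$. For genus $\geq2$, a symplectomorphism of $\Sigma$
is \emph{monotone} if on its mapping torus the class induced by $\sigma$ is
proportional to the Euler class of the vertical tangent bundle. By Seidel
\cite{Sei-1}, monotone maps form a group which surjects onto $\Map(\Sigma)$, and
the kernel consists of the Hamiltonian diffeomorphisms.

\begin{lem}\label{extend}
Let $Z\to S^2$ be a Lefschetz fibration of genus $\geq2$ with non-separating
vanishing cycles. Then $Z$ has a symplectic form with symplectic fibres and the
following property. Every monotone symplectomorphism $\varphi$ of $\Sigma$ whose
class lies in the monodromy group extends to a symplectomorphism of $Z$ which
equals $\varphi\times\id$ near $\Sigma$.
\end{lem}

\begin{proof}
The canonical class $K_Z$ is positive on the fibres, all of which are
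irreducible. The Thurston--Gompf construction \cite[\S10.2]{Go-St} therefore
gives a form $\omega$ with symplectic fibres in the class $K_Z+k[\Sigma]$,
$k\gg0$. Over a loop of regular values this class restricts to minus the
vertical Euler class. So symplectic parallel transport along any loop is
monotone, and $\varphi$ is the product of such a transport and a Hamiltonian
diffeomorphism of $\Sigma$.

The Hamiltonian factor extends by a cut-off in the product neighbourhood.
Parallel transport is given by embeddings $i_t:\Sigma\to Z$ whose velocity $V_t$
is $\omega$-orthogonal to $i_t(\Sigma)$. Hence there are functions $H_t$
vanishing on $i_t(\Sigma)$ with $dH_t=\omega(V_t,\cdot)$ along it, and their
Hamiltonian flow extends $i_t$. We obtain a symplectomorphism of $Z$ which
restricts to $\varphi$. It preserves the framing up to homotopy, since $\Sigma$
was moved through fibres. By uniqueness of symplectic tubular neighbourhoods it
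can be corrected to equal $\varphi\times\id$ near $\Sigma$.
\end{proof}

\subsection{A group without computable functions.}
The following is a form of a construction of Miller \cite{Mi-1}, see also
\cite{Ni-So}. It uses two embedding theorems. By Higman \cite{Hi}, a group with
generators $e_0,e_1,\dots$ and a recursively enumerable set of relations embeds
in a finitely presented group, with words for the $e_i$ computable from $i$. By
Rabin's construction \cite[Lemma 3.6]{Mi-2}, a finitely presented group with an
element $e\neq1$ embeds in a finitely presented group which is the normal
closure of $e$.

\begin{lem}\label{group}
There exists a non-trivial finitely presented group $G$, the normal closure of
an element $g$, with the following properties.

{\sl i)} Every computable function of words in the generators which depends only
on the element of $G$ represented by the word is constant.

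{\sl ii)} $G$ is perfect, and the groups $G/\ncl w$, $w\in G$, fall into
infinitely many isomorphism classes.
\end{lem}

\begin{proof}
{\sl i)} Let $A,B$ be disjoint recursively enumerable sets of positive integers
which are not separated by any recursive set. In the abelian group with
generators $e_0,e_1,\dots$ and relations $e_i=1$ for $i\in A$ and $e_i=e_0$ for
$i\in B$, the element $g:=e_0$ is non-trivial. Embed this group by the two
theorems in a finitely presented group $G=\ncl g$.

Given $u\in G$, write $u=\prod_jv_jg^{\pm1}v_j^{-1}$ and let $u_i$ be the word
obtained by substituting $e_i$ for $g$. Then $u_i=1$ in $G$ for $i\in A$ and
$u_i=u$ for $i\in B$. If a function $f$ as in the statement had
$f(u)\neq f(1)$, the recursive set $\{i:f(u_i)=f(1)\}$ would separate $A$ from
$B$.

{\sl ii)} Triviality in the abelianisation is decidable, so $G$ is perfect by
{\sl i)}. Suppose that there are only finitely many isomorphism classes, and fix
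a finite presentation of each. A search through Tietze transformations then
computes the class of $G/\ncl w$ from $w$. This function takes different values
at $1$ and $g$, contrary to {\sl i)}.
\end{proof}

Property {\sl i)} does not depend on the finite generating set.

\section{The word problem in monodromy groups.}

In this section $G$ is an arbitrary finitely presented group. We choose a
presentation $\langle a_1,\dots,a_n\mid r_1,\dots,r_m\rangle$ in which every
relator has the form $a_{i_1}\cdots a_{i_k}$ with $i_1<\dots<i_k$. It is
obtained from any finite presentation as follows. For each generator $s$ add a
generator $\bar s$ and the relator $s\bar s$, set $\bar{\bar s}:=s$, and write
the original relators as positive words. Replace every occurrence of a letter
$l$ in them by a new generator $t$, adding the relator $\bar l\,t$. List the new
generators last, in the order of their appearance.

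\subsection{The surface and the sliding maps.}\label{surface}
Let $P\subset\cc$ be a disc with $2n$ holes. Let $P_1,P_2\subset P$ be disjoint
discs with $n$ holes each, away from the outer boundary of $P$. Join a point
$p\in P_1$ to the holes of $P_1$ by disjoint arcs. The corresponding
anticlockwise lassos are free generators $a_1,\dots,a_n$ of
$\pi_1(P_1,p)=\ff_n$. We number them so that all increasing products, in
particular all $r_j$, are represented by simple loops. In the same way choose
$q\in P_2$ and generators $a'_i$ of $\pi_1(P_2,q)$. Join $p$ to $q$ by an arc
$\ell$ disjoint from the previous ones. Then $\pi_1(P,p)$ is free on the
$a_i,a_i'$, and we map it onto $G$ by $a_i\mapsto a_i$, $a'_i\mapsto a_i^{-1}$.

Let $P^\circ$ be $P$ with two small round discs $\Delta_p,\Delta_q$ of equal
radius, centred at $p,q$, removed. Take the double of $P^\circ$ along its whole
boundary; it has an \emph{upper} and a \emph{lower sheet}. Replace a small disc
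centred on the outer boundary circle of $P$ by a surface $H$ of genus $\geq2$
with one boundary component, and call the resulting closed surface $\Sigma$. Its
genus can be any sufficiently large number. Collapsing $H$ and folding the two
sheets together gives a map $\Sigma\to P$, and hence epimorphisms
\[
\rho_0:\pi_1(\Sigma)\to\pi_1(P),\qquad\rho:\pi_1(\Sigma)\to G .
\]
The base point is taken on the outer boundary circle.

\begin{defi}
A simple closed curve or a connected subsurface of $\Sigma$ is \emph{null} if
$\rho$ is trivial on its fundamental group.
\end{defi}

A twist along a null curve preserves $\rho$ up to conjugation. The group
$\ker\rho$ is normally generated by $\pi_1(H)$ and finitely many null curves in
$\Sigma\setminus H$. Indeed, one can take the doubles of arcs cutting $P^\circ$
into a disc, the circles $\partial\Delta_p$ and $\partial\Delta_q$, and simple
curves representing $a_ia'_i$ and $r_j$.

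Translating $\Delta_p$ along a loop in $P_1$ and extending this motion to an
isotopy supported in $P_1$ gives a diffeomorphism of $P^\circ$ which is the
identity near the boundary. With the appropriate convention for the direction of
the motion this is a homomorphism from $\ff_n$ to the mapping class group of
$P^\circ$. Let $\varphi_w\in\Map(\Sigma)$ be the slide along $w$ performed on
the upper sheet only, and $\psi_w$ the same slide on the lower sheet only.

Put $c:=\partial\Delta_p$. Let $d$ be the double of an arc from the base point
to $c$. Then $c$ and $d$ are null and meet once. The group $\pi_1(\Sigma)$ is
generated by $d$ and $\pi_1(\Sigma\setminus c)$, and $\rho$ maps the latter onto
$G$. Since a slide becomes isotopic to the identity once $\Delta_p$ is filled
in, and drags the end of the arc along the loop, we have
\begin{equation}\label{slide}
\rho\circ\varphi_w=\rho\ \text{ on }\pi_1(\Sigma\setminus c),\qquad
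\rho(\varphi_w(d))\ \text{ is conjugate to }w^{\pm1}.
\end{equation}
Consequently
\begin{equation}\label{pushout}
\pi_1(\Sigma)\big/\bigl(\ker\rho\cdot\ker(\rho\circ\varphi_w)\bigr)
\cong G/\ncl w .
\end{equation}

The next proposition adapts Mihailova's fibre product \cite{Mih} to groups
generated by Dehn twists.

\begin{prop}\label{finite}
There is a finite set of null curves in $\Sigma\setminus H$ such that the group
generated by the twists along them contains $\varphi_v$ for every $v\in\ff_n$
which is trivial in $G$.
\end{prop}

\begin{proof}
Let $\mathcal S$ be the group of mapping classes which are supported in
$\Sigma\setminus H$ and preserve $\ker\rho$. The twists along \emph{all} null
curves in $\Sigma\setminus H$ generate a normal subgroup $\mathcal N$ of
$\mathcal S$. We make three observations.

(a) The slide of $\Delta_p$ along a simple loop in $P\setminus\Delta_q$ is a
product of powers of the twists along $c$ and along the two curves parallel to
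the loop. If the loop is trivial in $G$, these curves are null, and the slide on
either sheet lies in $\mathcal N$. In particular $\varphi_{r_j}\in\mathcal N$.

(b) Consider an isotopy of $P$, fixed near $\partial P$, which moves the two
discs by translations and returns their union to itself. Apply its final map to
both sheets. This \emph{double} changes the folding map only by a homotopy, so
it lies in $\mathcal S$. This applies to $\alpha_i:=\varphi_{a_i}\psi_{a_i}$ and
to the double $\beta_i$ of the slide of $\Delta_q$ along $a'_i$ in $P_2$.

(c) The double $\varsigma$ of the half-twist exchanging the two discs along
$\ell$ is supported in the preimage of a disc neighbourhood of $\ell$. This
preimage is a null torus with two holes. Its mapping class group is generated by
Dehn twists, so $\varsigma\in\mathcal N$.

The conjugate $\varsigma\beta_i\varsigma^{-1}$ is the double of the slide of
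$\Delta_p$ along the lasso which runs beside $\ell$, passes $\Delta_q$, and then
follows $a'_i$. This lasso meets $a_i$ only at $p$. So the product of the two
lassos, in one of the two orders, is a simple loop, and it is trivial in $G$. By
(a), $\alpha_i\varsigma\beta_i\varsigma^{-1}$ is trivial in
$\mathcal S/\mathcal N$. By (c) we conclude that
\[
\delta_i:=\varphi_{a_i}\psi_{a_i}\beta_i\in\mathcal N .
\]
The supports of $\psi_{a_i}$ and $\beta_i$ are disjoint from that of every
$\varphi_w$. Therefore
$\delta_i\varphi_w\delta_i^{-1}=\varphi_{a_iwa_i^{-1}}$, and the group generated
by the $\delta_i$ and the $\varphi_{r_j}$ contains $\varphi_v$ for all $v$ in
the normal closure of the relators. These $n+m$ elements of $\mathcal N$ involve
only finitely many twists.
\end{proof}

\subsection{A Lefschetz fibration with prescribed monodromy.}
As in \cite{Ko}, we use twisted sums of a fibration on a ruled surface.

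\begin{prop}\label{fibration}
If the genus of $\Sigma$ is large enough, there is a Lefschetz fibration
$Z\to S^2$ with fibre $\Sigma$ such that
\begin{itemize}
\item[\sl i)] the vanishing cycles are non-separating and normally generate
$\ker\rho$;
\item[\sl ii)] the monodromy group contains $\varphi_v$ whenever $v=1$ in $G$;
\item[\sl iii)] there is a section of odd square.
\end{itemize}
\end{prop}

\begin{proof}
Let $B$ be a complex curve of genus $2n$ and $L$ a line bundle on it of large
degree. The system $|L\boxtimes\mathcal O(2)|$ on $B\times\cc\mathbb P^1$ is
very ample and its smooth members have genus $4n-1+\deg L$, which we take equal
to the genus of $\Sigma$. It contains a curve whose only singularity is a cusp,
namely $s_0t^2+s_1=0$, where the sections $s_0,s_1$ of $L$ have no common zero
and all their zeros are simple except for one triple zero of $s_1$. Perturb a
generic pencil through this curve to a Lefschetz pencil and blow up the base
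points. We obtain a fibration $Z_0$ with a section of square $-1$ and with two
vanishing cycles $b,b'$ meeting once. The vanishing cycles of such a pencil are
conjugate under monodromy, so all of them are non-separating. For the fibre
$\Sigma'$, the composite
$\rho':\pi_1(\Sigma')\to\pi_1(B)\to\ff_{2n}$ is onto and kills every vanishing
cycle.

Collapse the one-holed torus around $b\cup b'$ in $\Sigma'$, and a one-holed
torus inside $H\subset\Sigma$. Then $\rho'$ and $\rho_0$ descend to closed
surfaces of equal genus. By \cite{GKZ}, the kernels of two epimorphisms from a
closed orientable surface group onto the same free group are related by an
automorphism, hence by a diffeomorphism. We may take it orientation preserving,
because the exchange of the sheets, extended over the rest of $H$, preserves the
kernel and reverses orientation. We may also assume that it matches discs around
the two collapsed points. Reinserting the tori, we identify $\Sigma'$ with
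$\Sigma$ so that all vanishing cycles of $Z_0$ are null and $b\subset H$.

Let $\mathcal C$ be a finite set of null curves in $\Sigma\setminus H$ which
contains the curves of Proposition \ref{finite} and, together with $\pi_1(H)$,
normally generates $\ker\rho$. For $\gamma\in\mathcal C$ let $S_\gamma$ be a
regular neighbourhood of the union of $H$, $\gamma$, and an arc joining them.
This is a null subsurface of genus $\geq2$. By \cite[Corollary 4.16]{F-M},
$\tau_\gamma$ is a product of twists and inverse twists along finitely many
curves which are non-separating in $S_\gamma$. Add further non-separating curves
so that they normally generate $\pi_1(S_\gamma)$. Each of these curves is $h(b)$
for some diffeomorphism $h$ supported in $S_\gamma$. Such an $h$ is a product of
twists along null curves, so it sends null curves to null curves.

Conjugate the positive relator of $Z_0$ by each of these maps $h$ and
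concatenate the results, repeating one of them if necessary to make their number
odd. The corresponding fibration $Z$ has the three properties.
\end{proof}

\subsection{Proof of Theorem \ref{hurwitz}.}
Take $G$ from Lemma \ref{group} and let $W$ be the positive relator of $Z$.
Write $W^\varphi$ for the relator obtained by replacing every factor $\tau$ by
$\varphi^{-1}\tau\varphi$, and let $W(w)$ be the concatenation of $W$ and
$W^{\varphi_w}$. It is computable from $w$.

If $\varphi$ lies in the group generated by the factors of a positive relator
$W$, then $W^\varphi$ is Hurwitz equivalent to $W$ \cite[Lemma 6]{Au-1}. For
$v=1$ in $G$ this applies to $\varphi_v$, so
$W^{\varphi_{vw}}=(W^{\varphi_v})^{\varphi_w}$ is Hurwitz equivalent to
$W^{\varphi_w}$. Thus the Hurwitz class of $W(w)$ depends only on the image of
$w$ in $G$.

By \eqref{pushout} the total space of $W(w)$ has fundamental group $G/\ncl w$.
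Hence $W_0:=W(1)$ is not equivalent to $W(g)$, even after a global conjugation.
An algorithm recognising $W_0$ would give a non-constant computable function on
$G$, contradicting Lemma \ref{group}. \qed

\section{Simply connected manifolds with a given torus group.}

\subsection{Proof of Theorem \ref{realise}.}
Let $g\in\ff_n$ normally generate $G$. Equip the fibration $Z$ of Proposition
\ref{fibration} with the form of Lemma \ref{extend}. Choose monotone
representatives of the classes $\varphi_{a_i}$. Since $\ff_n$ is free, they
define a homomorphism to the monotone symplectomorphisms of $\Sigma$, which we
still denote by $w\mapsto\varphi_w$.

\step{Step 1. A Lagrangian torus with complement group $G/\ncl w$.}
Put $Y:=Z\#_{\varphi_g}Z$, with symplectic form $\omega_0$. Its neck contains
the Lagrangian torus
\[
T:=c\times S^1\times\{0\}.
\]
Fix another fibre $\Sigma_1$ in the first summand, away from the neck, and
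identify it with $\Sigma$ by parallel transport. Let $Y_w:=Y\#_{\varphi_w}Z$ be
the sum along $\Sigma_1$.

The neck containing $T$ divides $Y_w$ into two Lefschetz fibrations over discs.
By \eqref{pushout} the first one has fundamental group $G/\ncl w$, and
$\pi_1(\Sigma)$ maps to it by $\rho$. The second one has fundamental group $G$,
and $\pi_1(\Sigma)$ maps to it by $\rho\circ\varphi_g$. The circle $S^1$ is
trivial on both sides because there are sections. Hence
$\pi_1(Y_w)=G/\ncl{w,g}=1$.

In $Y_w\setminus T$ the two sides are glued only along
$(\Sigma\setminus c)\times S^1$. By \eqref{slide} the homomorphisms $\rho$ and
$\rho\circ\varphi_g$ agree on $\pi_1(\Sigma\setminus c)$, and they map it onto
$G$. So van Kampen's theorem gives
\begin{equation}\label{complement}
\pi_1(Y_w\setminus T)\cong G/\ncl w ,
\end{equation}
and in the same way $\pi_1(Y\setminus T)\cong G$. The parallel torus
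$T':=c\times S^1\times\{r\}$, $r\neq0$, has trivial image in these groups. Since
$G$ is perfect, the meridian of $T$ bounds in $Y\setminus T$, so $[T]$ is
rationally non-zero. A section can be chosen to miss $T$, and it meets
$\Sigma_1$ once. Hence $[T]$ and $[\Sigma_1]$ are linearly independent in $Y$.

\step{Step 2. Inserting an elliptic surface.}
We now perturb $T$ to a symplectic torus and sum with a rational elliptic
surface, as in \cite{Go}. We do this in an explicit model.

Let $E:=\cc/\zz[i]$, with coordinate $\xi$. The product coordinates of the neck
identify a neighbourhood of $T$ with $U:=E\times\{|\zeta|\leq2R\}$ in such a way
that $\omega_0=\operatorname{Re}(d\xi\wedge d\zeta)$ and $T'$ is one of the tori
$E\times\{\zeta\}$. Let $I$ be the complex structure of $U$. By the linear
independence just shown, there is a closed $2$-form $\beta$ on $Y$ which
vanishes near $\Sigma_1$ and equals on $U$ the K\"ahler form of the flat metric
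$|d\xi|^2+|d\zeta|^2$. Let $J_0$ be an $\omega_0$-compatible structure on $Y$
whose metric on $U$ is this flat metric; it anticommutes with $I$ there. Fix
$\varepsilon>0$ so small that $\omega_1:=\omega_0+\varepsilon\beta$ tames $J_0$.
On $U$ the form $\omega_1$ tames $I$ as well, because $\omega_0(v,Iv)=0$.

Let $\pi:S\to\cc\mathbb P^1$ be the smooth relatively minimal elliptic surface
\[
y^2=x^3+(z^4-1)x,\qquad\pi=z .
\]
It is rational, it has a section, and its singular fibres lie over the fourth
roots of unity. The form $(dx/y)\wedge dz$ is holomorphic and nowhere zero over
$\cc$. So for a constant $\lambda\neq0$ the form
$\alpha:=\lambda z\,(dx/y)\wedge dz$ vanishes exactly along the smooth fibre
\[
F:=\pi^{-1}(0).
\]
Wherever $\mu=(z^4-1)^{1/4}$ has a single-valued branch, the substitution
$x=\mu^2x_0$, $y=\mu^3y_0$ trivialises the fibration, with fibre $E$. This
applies near $z=0$ and on $\{|z|>1\}$, and in the second case the trivialisation
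extends over $z=\infty$. On $\{|z|>1\}$ the form $\alpha$ is a constant multiple
of $\lambda(1-z^{-4})^{-1/4}d\xi\wedge dz$. This has no residue at infinity.
Hence $\alpha=d\xi\wedge d\zeta$ for a function
$\zeta=\mathrm{const}\cdot\lambda\,(z+O(z^{-3}))$. For small $\lambda$ it maps a
punctured neighbourhood of infinity biholomorphically onto $\{|\zeta|>R/3\}$.

Let $N\subset S$ be the part over the disc which contains $z=0$ and is bounded
by $|\zeta|=R$. It is simply connected, being the exterior of a fibre in a
simply connected surface with a section. Define
\[
Z':=\bigl(Y\setminus E\times\{|\zeta|<R\}\bigr)\cup N,
\]
where the gluing preserves the coordinates $(\xi,\zeta)$. The complex structure
$I$ extends over $N$.

Next we extend $\omega_1$ over $N$. Let $\kappa$ be a K\"ahler form on $S$ for
which the fibres have area $\varepsilon$. On the collar
$E\times\{R/2\leq|\zeta|\leq R\}$ the forms $\kappa$ and $\omega_1$ are
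cohomologous, since they give $E$ the same area and each extends over the
product of $E$ with a disc. Write $\omega_1=\kappa+d\vartheta$ there. Let
$\chi(\zeta)\in[0,1]$ be $0$ near $|\zeta|=R/2$ and $1$ near $|\zeta|=R$. Let
$\varpi\geq0$ be a $2$-form on the base disc which is positive on the support of
$d\chi$ and vanishes near the boundary. The form
$\kappa+d(\chi\vartheta)$ is positive on the fibres and tames $I$ outside the
support of $d\chi$. Therefore
\[
\kappa+d(\chi\vartheta)+k\,\pi^*\varpi
\]
tames $I$ on all of $N$ for large $k$. It equals $\omega_1$ near $\partial N$,
so it completes $\omega_1$ to a symplectic form on $Z'$.

Put $X_w:=Z'\#_{\varphi_w}Z$, the sum along $\Sigma_1$, and denote its
symplectic form by $\omega$. Smoothly, $X_w$ is $Y_w$ with a neighbourhood of
$T$ replaced by $N$. If $w'=vw$ with $v=1$ in $G$, then $\varphi_v$ extends over
$Z$ by Proposition \ref{fibration} and Lemma \ref{extend}. This extension and
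the identity of $Z'$ fit together to a symplectomorphism $X_w\to X_{w'}$. This
proves part {\sl ii)}.

\step{Step 3. The topology of $X_w$ and of $X_w\setminus F$.}
Since $N$ is simply connected, $\pi_1(X_w)$ is a quotient of $\pi_1(Y_w)=1$. The
Euler characteristic and the signature do not depend on the gluing map. The sum
of the sections in the three copies of $Z$ misses $T$ and has odd square. The
torus $F$ and the surface $\Sigma_1$ are disjoint symplectic surfaces of square
zero, and only the second one meets this section. They span an isotropic plane,
so $b^\pm\geq2$. Thus the intersection forms of the $X_w$ are odd, indefinite,
and of the same rank and signature. Part {\sl i)} follows from \cite{Fr}.

Choose in the base of $N$ a smaller disc which contains the four singular values
but not $0$. Its preimage is diffeomorphic to $N$, hence simply connected. Up to
homotopy $N\setminus F$ is the union of this preimage and $E\times S^1$ along a
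fibre. So $\pi_1(N\setminus F)=\zz$, and $\pi_1(\partial N)$ maps onto this
group with kernel $\pi_1(T')$. By Step 1 this kernel is already trivial in
$\pi_1(Y_w\setminus T)$. Hence \eqref{complement} gives
\begin{equation}\label{torusgroup}
\pi_1(X_w\setminus F)\cong G/\ncl w .
\end{equation}
This group is perfect, so the meridian of $F$ bounds in the complement and
$[F]$ is primitive. By adjunction $[F]$ is a torus class.

\step{Step 4. A structure for which $F$ is the only curve in its class.}
The form $\operatorname{Re}\alpha$ on $N$ and the unperturbed symplectic form of
$Y_w$ outside $N$ agree near $\partial N$. They define a closed $2$-form $\eta$
on $X_w$ with $\int_F\eta=0$. We construct an $\omega$-tame structure $J$ which
equals $I$ along $F$ and is tamed by $\eta$ on $X_w\setminus F$.

On $N$ we use the structures of Lee and Parker \cite{Le-Pa}. Near $F$ choose a
coordinate $t$ on the base with $\alpha=t\,d\xi\wedge dt$. Take a Hermitian
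metric on $N$ equal to $|d\xi|^2+|dt|^2$ near $F$ and to $|d\xi|^2+|d\zeta|^2$
near $\partial N$. Define an endomorphism $Q$ by
$\langle Qu,v\rangle=\eta(u,v)$. It anticommutes with $I$, equals $J_0$ near
$\partial N$, and satisfies $Q^2=-e\cdot\id$ for a smooth function $e\geq0$
which vanishes exactly on $F$. For small $\delta>0$ the almost complex structure
\[
J:=(1+\delta^2e)^{-1/2}(I+\delta Q)
\]
is tamed by $\omega$, and $\eta(v,Jv)=\delta(1+\delta^2e)^{-1/2}|Qv|^2$.

On $E\times\{R\leq|\zeta|\leq2R\}$ continue $J$ by
$\cos\theta\cdot I+\sin\theta\cdot J_0$, where $\theta$ increases with $|\zeta|$
from $\arctan\delta$ to $\pi/2$. Here $\eta(v,Jv)=\sin\theta\,|v|^2$ and
$\omega(v,Jv)=(\sin\theta+\varepsilon\cos\theta)|v|^2$. On the rest of the
support of $\beta$ take $J_0$, which is tamed by both forms. Everywhere else
$\omega=\eta$, and we extend $J$ as a tame structure.

Every $J$-holomorphic curve has non-negative $\eta$-area, and the area is
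positive unless the curve lies in $F$. Since $\int_F\eta=0$, the torus $F$ is
the only positive combination of $J$-holomorphic curves in its class.

It remains to check regularity. Near $F$ we have
$Q(u_1,u_2)=(-\bar t\,\bar u_2,\ \bar t\,\bar u_1)$ in the coordinates
$(\xi,t)$. So, to first order in $f$, the graph $t=f(\xi)$ is $J$-holomorphic
when $df(iu)=i\,df(u)+\delta\bar f\,\bar u$ for all $u$, that is, when
\[
\frac{\partial f}{\partial\bar\xi}=\frac{i\delta}{2}\,\bar f .
\]
A solution satisfies
$4\,\partial^2f/\partial\xi\,\partial\bar\xi=\delta^2f$. Multiplying by $\bar f$
and integrating over $E$ gives $f=0$. The normal operator is thus injective, and
being of index zero it is invertible. Part {\sl iii)} now follows from
Proposition \ref{invariance}, {\sl ii)}, and \eqref{torusgroup}. \qed

\subsection{Proof of Theorem \ref{main} and Corollary \ref{dicho}.}
Apply Theorem \ref{realise} to the group $G$ of Lemma \ref{group}.

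\smallskip\noindent
{\it Part i)} is contained in Theorem \ref{realise}.

\smallskip\noindent
{\it Part ii).} The groups $G/\ncl w$ fall into infinitely many isomorphism
classes, and each is a torus group of the corresponding $X_w$. By Proposition
\ref{invariance} one deformation class accounts for only finitely many of them.

\smallskip\noindent
{\it Part iii).} By Theorem \ref{realise}, {\sl ii)}, such a function depends
only on the image of $w$ in $G$. It is constant by Lemma \ref{group}.

\smallskip
Now fix $w_0$ and let $f(w)$ be $1$ if $X_w$ is equivalent to $X_{w_0}$, in
either of the two senses, and $0$ otherwise. This function is not constant by
{\it ii)}, so it is not computable by {\it iii)}. The theorem is proved.

If all $X_w$ are diffeomorphic, then {\it ii)} gives the first alternative of
Corollary \ref{dicho}. Otherwise the function which records whether $X_w$ is
diffeomorphic to $X_{w_0}$ is not constant, hence not computable. This is the
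second alternative. \qed

\end{document}
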